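\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\bR}{\overline{\mathcal{R}}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Selection of a zonal jet by noise]{Selection of a zonal jet by noise\\ in the inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

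\begin{document}

\begin{abstract}
We study a two-dimensional hyperviscous fluid in a uniform shear, driven by a noise whose size is the square root of the viscosity. The inviscid equation has infinitely many invariant measures. Suppose that the dissipation has order greater than three, and that the noise has a small fixed amplitude and no zonal component. We prove that all invariant measures of the viscous equation converge, at a polynomial rate, to one Dirac mass. It sits at a nontrivial jet, for which dissipation balances the Reynolds stress of the linearized flow. This selection is stable under the addition of a zonal noise.
\end{abstract}
\maketitle

\section{Introduction}

The two-dimensional Euler equation has far too many invariant measures for its conservation laws to say which of them describes a real fluid. One way of making a choice is to add a viscosity $\nu$ and a noise of size $\sqrt\nu$, wait for a statistical equilibrium, and then let $\nu\to0$. Kuksin \cite{Kuk04} proved that the invariant measures so obtained are tight, and that their limit points are invariant for the Euler equation. A number of properties of these limit points are known \cite{Kuk08,KS,GSV}, and the construction has been carried out with hyperviscosity \cite{Lat,BF}. It is a long-standing problem to decide whether the limit is unique and to single it out among the invariant measures of the Euler equation. See for instance the introduction of \cite{Kuk13}.

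The problem has been solved for some equations whose fast motion is simpler. Kuksin \cite{Kuk13} treats weakly nonlinear Ginzburg--Landau equations. For passive scalars, which obey a linear equation, the limit is identified in \cite{BCG,BC}. Sznitman and Widmayer \cite{SW} obtain a unique limit for the energy and enstrophy of a Galerkin system to which a random stirring has been added.

For the fluid itself there is a prediction. Bouchet, Nardini and Tangarife \cite{BNT} argued by formal averaging that the flow stays near a zonal jet, that is, a flow parallel to the $x$-axis. The jet should obey a closed kinetic equation, in which the Reynolds stress is computed from the linearized Euler equation. The steady states of this equation are those of the structural stability theory of Farrell and Ioannou \cite{FI}.

In this paper we prove that the limit is unique, and that it agrees with this prediction, for the hyperviscous Navier--Stokes and $\beta$-plane equations in a background Couette flow. The nonlinearity is that of the Euler equation, without truncation, and the noise has the scaling of \cite{Kuk04}. We know of no earlier identification of the limit for this nonlinearity, apart from the special forces which leave an explicit Gaussian measure invariant at every viscosity.

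The closest rigorous work is that of Arbon and Bedrossian \cite{AB}, who prove an averaging principle near Couette flow in a channel. They treat ordinary viscosity, with a noise much smaller than $\sqrt\nu$ and with initial data whose non-zonal part is of size $o(\sqrt\nu)$. For deterministic forces see Masmoudi, Raees and Zhao \cite{MRZ}. A theorem which starts from small data cannot determine the invariant measures, since these might live in a turbulent regime elsewhere in phase space. Our main task is to exclude such a regime.

The only information available on an arbitrary solution is the enstrophy balance, which bounds the time average of an $H^p$ norm. We show that once this average is small, the non-zonal vorticity is removed one scale after another, down to the dissipative scale. The argument follows the pattern of an $\e$-regularity theorem \cite{CKN}, and uses a variant of the Fourier multiplier of \cite{Zil,BVW} to measure inviscid damping. We then identify the jet by the perturbed test function method \cite{PSV}. The corrector is built with Friedrichs' method of similar operators \cite{Fri}.

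Our results need a dissipation comparable to $(1-\Delta)^p$ with $p>3/2$. This includes biharmonic viscosity but not ordinary viscosity. The exponent $3/2$ is the one below which Lin and Zeng \cite{LZ} found non-parallel steady flows arbitrarily close to Couette flow. The case $p\le 3/2$, and the case with no background shear, are left open.

\section{Model System}

We work on $\T\times\R$, where $\T=\R/2\pi\Z$, with the measure $dx\,dy/2\pi$. The $L^2$ inner product and norm are $(\cdot,\cdot)$ and $\|\cdot\|$. The Fourier variable is $\xi=(k,\eta)\in\Z\times\R$, and $\int d\xi$ means $\sum_k\int d\eta$. We set $\jb\xi=(1+|\xi|^2)^{1/2}$ and $\|\omega\|_r=\|\jb\xi^r\hat\omega\|_{L^2}$. A function is \emph{zonal} if it depends only on $y$. We write $\Pi$ for the average over $x$, and call $f$ \emph{non-zonal} if $\Pi f=0$.

The velocity of the fluid is $(y,0)+u$. The vorticity $\omega$ of $u=(u_1,u_2)$ solves
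\begin{equation}\label{main}
d\omega+\big(y\partial_x\omega+\beta u_2+u\cdot\nabla\omega+\nu A\omega\big)dt=\sqrt\nu\,dW,
\qquad u=(-\partial_y,\partial_x)\Delta^{-1}\omega .
\end{equation}
Here $\nu\in(0,1]$, and $\beta\in\R$ is arbitrary. The operator $A$ is a Fourier multiplier with an even symbol $a$ such that
\[
a_1\jb\xi^{2p}\le a(\xi)\le a_2\jb\xi^{2p},\qquad a_1>0,\quad p>\tfrac32 .
\]
An example is $A=1-\Delta+\Delta^2$, which combines friction, viscosity and hyperviscosity. The state space is the Hilbert space $\HH$ of real $\omega$ with $\|\omega\|^2+\|u\|^2<\infty$. The noise is $W=\sum_jg_jW^j$, where the $W^j$ are independent standard Brownian motions and $\sum_j\|g_j\|_\HH^2<\infty$. We put
\[
\e^2=\sum_j\|g_j\|^2,\qquad \e_0^2=\sum_j\|\Pi g_j\|^2,\qquad \tilde g_j=g_j-\Pi g_j .
\]
When $\nu=0$ every zonal function is a steady state. Hence every probability measure on zonal functions is invariant for the inviscid equation.

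We will always write $\omega=Q+f$ with $Q=\Pi\omega$. The velocity of $Q$ is $(U,0)$, where $U'=-Q$, and the velocity of $f$ is $v=(v_1,v_2)$. Then
\begin{equation}\label{split}
\begin{aligned}
dQ&=\big[\RR(f)-\nu AQ\big]dt+\sqrt\nu\,\Pi\, dW,\\
df&=\big[L_0f+B_Qf-(1-\Pi)(v\cdot\nabla f)-\nu Af\big]dt+\sqrt\nu\,(1-\Pi)\,dW,
\end{aligned}
\end{equation}
where
\begin{gather*}
L_0f=-y\partial_xf-\beta v_2,\qquad B_Qf=-U\partial_xf-Q'v_2,\\
\RR(f)=-\Pi(v\cdot\nabla f)=-\partial_y\Pi(v_2f)=\partial_y^2\,\Pi(v_1v_2).
\end{gather*}
Thus $L_Q=L_0+B_Q$ is the Euler operator linearized at the jet $y+U$. The effect on this jet of the linearized flow driven by $W$ is
\begin{equation}\label{Rbar}
\bR(Q)=\sum_j\int_0^\infty\RR\big(e^{tL_Q}\tilde g_j\big)\,dt .
\end{equation}
The steady states of the kinetic equation of \cite{BNT}, without zonal noise, are the solutions of
\begin{equation}\label{steady}
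AQ=\bR(Q).
\end{equation}

\section{Main Results}

Fix $s$ with $3/2<s<\min(p,2)$, and let $\BB_R$ be the set of zonal $Q\in\HH$ with $\|Q\|_s+\|U\|\le R$. The positive constants $c,C,\kappa,R,\e_*,\nu_0$ below depend only on $A$, $\beta$ and $s$. In particular they do not depend on $\nu$ or on the noise.

\begin{theorem}\label{thm:jet}
There exist $R$ and $\e_*$ such that, if $\e\le\e_*$, then \eqref{Rbar} converges in $H^{-s}$ for all $Q\in\BB_R$, and \eqref{steady} has exactly one solution $Q_*$ in $\BB_R$. It satisfies
\[
\|Q_*\|_{2p-s}\le C\e^2,\qquad \|Q_*-A^{-1}\bR(0)\|_{2p-s}\le C\e^4 ,
\]
and $Q_*\ne0$ unless all the $g_j$ are zonal.
\end{theorem}

\begin{theorem}\label{thm:main}
Suppose that $\e\le\e_*$ and $\e_0=0$. For each $\nu\in(0,1]$ equation \eqref{main} has an invariant probability measure on $\HH$, and every such measure $\mu^\nu$ satisfies
\[
\int\|\omega-Q_*\|\,\mu^\nu(d\omega)\le C\nu^\kappa .
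\]
Consequently $\mu^\nu\Rightarrow\delta_{Q_*}$ as $\nu\to0$, in $H^r$ for every $r<p$. Moreover, for every initial condition in $\HH$,
\[
\limsup_{t\to\infty}\E\|\omega(t)-Q_*\|\le C\nu^\kappa .
\]
\end{theorem}

A zonal noise makes the jet fluctuate, and we then have the following.

\begin{theorem}\label{thm:zonal}
Suppose that $0<\e_0\le\e\le\e_*$. Invariant probability measures exist, and the two bounds of Theorem~\ref{thm:main} hold with right-hand side $C(\nu^\kappa+\e_0|\log\e_0|^{1/2})$. In addition, for $\nu\le\nu_0$,
\begin{equation}\label{mass}
\mu^\nu\big\{\|\omega-\Pi\omega\|>\nu^\kappa\big\}\le C\big(\nu+e^{-c/\e_0^2}\big).
\end{equation}
The family $\mu^\nu$ is tight in $L^2_{\rm loc}$, and each of its limit points as $\nu\to0$ gives mass at least $1-Ce^{-c/\e_0^2}$ to the steady zonal flows.
\end{theorem}

\begin{remark}
Since the constants do not depend on the noise, $\delta_{Q_*}$ is still the limit if one adds a zonal noise whose amplitude tends to zero with $\nu$, however slowly. Note also that $\int(A\omega,\omega)\,d\mu^\nu=\e^2/2$ for every $\nu$, while $(AQ_*,Q_*)\le C\e^4$. For small $\e>0$ the enstrophy balance is therefore lost in the limit of Theorem~\ref{thm:main}.
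\end{remark}

Section~\ref{sec:exist} collects the facts about \eqref{main} at fixed $\nu$. Section~\ref{sec:det} studies the inviscid dynamics and proves Theorem~\ref{thm:jet}. Section~\ref{sec:fast} shows that every solution reaches a small neighborhood of the zonal flows and stays there for a long time. Section~\ref{sec:conv} shows that the zonal part then converges to $Q_*$. Theorems~\ref{thm:main} and~\ref{thm:zonal} are deduced in Section~\ref{sec:proof}.

\section{Existence of Invariant Measures}\label{sec:exist}

The material in this section is standard, and we only indicate how to accommodate the shear and the unbounded domain.

\begin{proposition}\label{prop:exist}
For each $\omega(0)\in\HH$, equation \eqref{main} has a unique solution with paths in $C([0,\infty);\HH)\cap L^2_{\rm loc}([0,\infty);H^p)$. The solutions form a strong Markov process, and
\begin{gather}
d\|\omega\|^2=\big[-2\nu(A\omega,\omega)+\nu\e^2\big]dt+2\sqrt\nu\,(\omega,dW),\label{enst}\\
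\E\|\omega(t)\|^2\le e^{-2a_1\nu t}\|\omega(0)\|^2+\e^2/(2a_1).\label{moment}
\end{gather}
There is an invariant probability measure, and each one satisfies $\int(A\omega,\omega)\,d\mu^\nu=\e^2/2$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
In the coordinates $(x-ty,y)$ the term $y\partial_x\omega$ disappears and $A$ has the symbol $a(k,\eta-kt)$. On bounded time intervals this is comparable to $\jb\xi^{2p}$. We thus have a parabolic equation in the triple $V\subset\HH\subset V^*$, where $V=\HH\cap H^p$. Since $\|u\omega\|_{L^{4/3}}\le C\|\omega\|_\HH^2$ and $L^{4/3}\subset H^{-1/2}$, the nonlinearity $\operatorname{div}(u\omega)$ is a bounded quadratic map from $\HH$ to $V^*$. The contraction principle gives a unique local solution, depending continuously on the data.

It\^o's formula gives \eqref{enst}, and hence \eqref{moment}. It also gives the energy balance, in which the only term due to the shear is $-2(v_1,v_2)$, of size at most $\|\omega\|^2$. So solutions are global, and $\sup_t\E\|\omega(t)\|_\HH^2<\infty$ for fixed $\nu$.

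Let $z$ solve \eqref{main} with $u\cdot\nabla\omega$ deleted and $z(0)=0$. The energy and enstrophy estimates for $\omega-z$ hold path by path, because the new terms are controlled by $\|\nabla^2\Delta^{-1}z\|_{L^\infty}+\|\nabla z\|_{L^4}\le C\|z\|_p$. By the Aubin--Lions lemma on bounded sets and by uniqueness, weakly convergent initial conditions then give solutions which converge weakly in $\HH$ at each time. The semigroup therefore preserves bounded sequentially weakly continuous functions. Such a semigroup on a separable Hilbert space has an invariant probability measure as soon as one trajectory is bounded in probability \cite{MS}.

Finally, \eqref{moment} and Jensen's inequality, applied to $\min(\|\omega\|^2,n)$, show that $\int\|\omega\|^2d\mu^\nu\le\e^2/(2a_1)$. The last claim then follows from \eqref{enst}.
\end{proof}

The same change of coordinates justifies It\^o's formula for any quadratic form whose operator is bounded on $L^2$ and on $H^p$ and has a bounded commutator with $y\partial_x$. All the forms to which we apply it are of this kind.

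\section{The Deterministic Dynamics}\label{sec:det}

Fix $\sigma\in(1/2,s/3)$ and put $\gamma=s-2\sigma$, so that $1/2<\sigma<\gamma<1$. For $k\ne0$ let $w_k(\eta)=\jb{\eta/k}^{-2\sigma}$. We will often use
\begin{equation}\label{peetre}
w_k(\eta+\lambda)\le C\jb\lambda^{2\sigma}w_k(\eta),\qquad
|\hat v_2(k,\eta)|\le|k|^{-1}w_k(\eta)|\hat f(k,\eta)| .
\end{equation}
For a function $h$ on $\R$ and $\vartheta\in\{\sigma,\gamma\}$ we set $\|h\|_{(\vartheta)}=\|\jb\lambda^\vartheta h\|_{L^2}$. Since $\vartheta>1/2$, this norm controls $\|h\|_{L^1}$, and $\|h_1*h_2\|_{(\vartheta)}\le C\|h_1\|_{(\vartheta)}\|h_2\|_{(\vartheta)}$. Throughout this section $f$ and $g$ are non-zonal.

\subsection{A monotone quantity}

Let $M$ be the multiplier with symbol $M_k(\eta)=1+\int_{-\infty}^{\eta/k}\jb t^{-2\sigma}dt$, and define
\[
E(f)=(Mf,f),\qquad D(f)=\int w_k(\eta)|\hat f|^2d\xi,\qquad X_N(f)=D(f)+N^{-2p-2\sigma}\|f\|_p^2 .
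\]
Then $\|f\|^2\le E(f)\le C\|f\|^2$. In Fourier variables $L_0=k\partial_\eta+i\beta k|\xi|^{-2}$, so that
\begin{equation}\label{virial}
2(Mf,L_0f)=-D(f).
\end{equation}

\begin{lemma}\label{lem:interp}
For $N\ge2$ and $-\sigma\le r\le p$,
\[
\|f\|_r^2\le N^{2r+2\sigma}X_N(f),\qquad \|v\|_{L^\infty}\le CN^{2\sigma-1}X_N(f)^{1/2}.
\]
In particular $\|v\|_{L^\infty}\|f\|_1\le CN^sX_N(f)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
For the first bound, use $w_k(\eta)\ge\jb\xi^{-2\sigma}$ and split the integral at $\jb\xi=N$. For the second, split $\int|\xi|^{-1}|\hat f|\,d\xi$ at $|\xi|=N^2$. By the Cauchy--Schwarz inequality the inner part is at most
\[
D(f)^{1/2}\Big(\sum_{k\ne0}|k|^{-2\sigma}\int_{|\eta|\le N^2}|\eta|^{2\sigma-2}d\eta\Big)^{1/2}\le CN^{2\sigma-1}D(f)^{1/2}.
\]
The outer part is at most $CN^{-2p}\|f\|_p\le CX_N(f)^{1/2}$. The last claim follows because $3\sigma<s$.
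\end{proof}

\begin{lemma}\label{lem:conv}
For $h\ge0$,
\begin{equation}\label{conv}
\sum_{k\ne0}\iint h(\eta-\eta')\frac{w_k(\eta')}{|k|}|\hat g(k,\eta)||\hat f(k,\eta')|\,d\eta\,d\eta'
\le C\|h\|_{(\sigma)}D(f)^{1/2}D(g)^{1/2}.
\end{equation}
Moreover $\|\RR(f)\|_{-s}\le CD(f)$ and $|(Mf,B_Qf)|\le C\|Q\|_sD(f)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:conv}]
We have $w_k(\eta)^{-1/2}\le C\jb{\eta-\eta'}^\sigma+Cw_k(\eta')^{-1/2}$. For fixed $k$, Young's inequality gives
\[
\big\|w_k^{-1/2}\big(h*w_k|\hat f|\big)\big\|_{L^2}\le C\|h\|_{(\sigma)}\|w_k\hat f\|_{L^1}+C\|h\|_{L^1}\|w_k^{1/2}\hat f\|_{L^2}.
\]
Since $\|w_k\hat f\|_{L^1}\le C|k|^{1/2}\|w_k^{1/2}\hat f\|_{L^2}$, we obtain \eqref{conv} by the Cauchy--Schwarz inequality.

By \eqref{peetre} and \eqref{conv}, $|(\varphi'v_2,g)|\le C\|\varphi\|_sD(f)^{1/2}D(g)^{1/2}$ for zonal $\varphi$. This bounds both $(\varphi,\RR(f))=(\varphi'v_2,f)$ and $(Mf,Q'v_2)$. There remains $2(Mf,U\partial_xf)=([M,U\partial_x]f,f)$. With $\lambda=\eta-\eta'$, the kernel of this commutator is bounded by
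\[
|k\hat U(\lambda)||M_k(\eta)-M_k(\eta')|\le|\hat Q(\lambda)|\int_0^1w_k(\eta'+t\lambda)\,dt
\le C\jb\lambda^{2\sigma}|\hat Q(\lambda)|\sqrt{w_k(\eta)w_k(\eta')}.
\]
We conclude by Young's inequality, since $\|\jb\lambda^{2\sigma}\hat Q\|_{L^1}\le C\|Q\|_s$.
\end{proof}

Let $P_N$ be the projection on the zonal modes with $\jb\eta\le N$, and let $\chi_N$ be the multiplier $\min(1,\jb\eta^{2s}/N^{2s})$. We measure the distance from $\omega$ to the small smooth jets, at resolution $N$, by
\begin{align*}
G_N(\omega)&=N^{2s}\big[E(f)+(\chi_NQ,Q)\big]\\
&=\|P_NQ\|_s^2+N^{2s}\big[E(f)+\|Q-P_NQ\|^2\big].
\end{align*}

\begin{proposition}\label{prop:key}
Let $N\ge2$, and let $\chi$ be an even multiplier with $0\le\chi\le\chi_N$. The derivative of $I=E(f)+(\chi Q,Q)$ along the inviscid dynamics, namely
\[
\dot I=2\big(Mf,L_0f+B_Qf-v\cdot\nabla f\big)+2\big(\chi Q,\RR(f)\big),
\]
satisfies $\dot I\le-D(f)+C_1G_N(\omega)^{1/2}X_N(f)$.
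\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Write $Q=P_NQ+Q_h$, and let $U_h$ be the velocity of $Q_h$. Each of $\|f\|$, $\|Q_h\|$ and $\|\chi Q\|$ is at most $N^{-s}G_N^{1/2}$. By Lemma~\ref{lem:conv}, $|(Mf,B_{P_NQ}f)|\le CG_N^{1/2}D(f)$. Since $v$ is divergence free, $(Mf,Q_h'v_2)=-(v\cdot\nabla Mf,Q_h)$. Hence, by Lemma~\ref{lem:interp},
\begin{multline*}
|(Mf,Q_h'v_2)|+|(Mf,v\cdot\nabla f)|+|(\chi Q,\RR(f))|\\
\le CN^{-s}G_N^{1/2}\|v\|_{L^\infty}\|f\|_1\le CG_N^{1/2}X_N .
\end{multline*}
Finally $\|U_h\|_{L^\infty}\le CN^{-1/2}\|Q_h\|$, so that
\[
|(Mf,U_h\partial_xf)|\le CN^{-1/2}\|Q_h\|\,\|f\|\,\|f\|_1\le CN^{2\sigma+1/2}\|Q_h\|X_N\le CG_N^{1/2}X_N .
\]
Together with \eqref{virial} this proves the claim.
\end{proof}

\subsection{Quadratic forms and their time integrals}

We consider real symmetric bilinear forms of the shape
\[
K(f,g)=\sum_{k\ne0}\iint K_k(\eta,\eta')\overline{\hat f(k,\eta)}\,\hat g(k,\eta')\,d\eta\,d\eta' .
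\]
Symmetry means that $K_k(\eta,\eta')=K_{-k}(-\eta',-\eta)$. Let $Jf(x,y)=f(-x,y)$. We call $K$ \emph{odd} if $K(Jf,Jg)=-K(f,g)$, that is, if $K_{-k}=-K_k$. An even function $h\ge0$ is a \emph{majorant} of $K$ if
\[
|K_k(\eta,\eta')|\le h(\eta-\eta')\,|k|^{-1}\big(w_k(\eta)+w_k(\eta')\big).
\]
For $\vartheta\in\{\sigma,\gamma\}$ let $\|K\|_{[\vartheta]}$ be the infimum of $\|h\|_{(\vartheta)}$ over all majorants. The odd forms for which it is finite make up a Banach space $\KK_\vartheta$. By \eqref{conv},
\begin{equation}\label{KD}
|K(f,g)|\le C\|K\|_{[\sigma]}D(f)^{1/2}D(g)^{1/2}.
\end{equation}
For real zonal $\varphi$, let $R_\varphi$ be the symmetric form with $R_\varphi(f,f)=(\varphi,\RR(f))=(\varphi'v_2,f)$. It is odd, and by \eqref{peetre} it has the majorant $|\lambda\hat\varphi(\lambda)|$. So $\|R_\varphi\|_{[\gamma]}\le C\|\varphi\|_s$.

By \eqref{virial}, $\int_0^\infty D(e^{tL_0}f)\,dt\le E(f)$. For $K\in\KK_\sigma$ we may therefore define
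\begin{align*}
\Gamma K(f,g)&=\int_0^\infty K(e^{tL_0}f,e^{tL_0}g)\,dt,\\
T_QK(f,g)&=\Gamma K(B_Qf,g)+\Gamma K(f,B_Qg).
\end{align*}
Then $\Gamma K(L_0f,g)+\Gamma K(f,L_0g)=-K(f,g)$, and so
\begin{equation}\label{homol}
2\,\Gamma K(f,L_Qf)=-(K-T_QK)(f,f).
\end{equation}

\begin{lemma}\label{lem:forms}
Let $K\in\KK_\vartheta$ have the majorant $h$. Then, with $\lambda=\eta-\eta'$ and $\xi=(k,\eta)$,
\begin{equation}\label{Gker}
|(\Gamma K)_k(\eta,\eta')|\le Ch(\lambda)\min\big(1,\jb\lambda^{2\sigma}|\xi|^{1-2\sigma}\big).
\end{equation}
In particular $|\Gamma K(f,g)|\le C\|K\|_{[\sigma]}\|f\|\|g\|$. Moreover $T_QK\in\KK_\vartheta$, and
\[
\|T_QK\|_{[\vartheta]}\le C_2\|Q\|_s\|K\|_{[\vartheta]} .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:forms}]
Put $\zeta_k(\eta)=(\beta/k)\arctan(\eta/k)$. The Fourier transform of $e^{tL_0}f$ is $e^{i\zeta_k(\eta+kt)-i\zeta_k(\eta)}\hat f(k,\eta+kt)$. Hence, with $\Phi_k(\eta,\eta')=e^{i\zeta_k(\eta)-i\zeta_k(\eta')}$,
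\begin{equation}\label{Gformula}
(\Gamma K)_k(\eta,\eta')=\overline{\Phi_k(\eta,\eta')}\int_0^\infty(\Phi_kK_k)(\eta-kt,\eta'-kt)\,dt .
\end{equation}
The map $(\eta,\eta')\mapsto(-\eta',-\eta)$ preserves each line $\{\eta-\eta'=\lambda\}$ and leaves $\Phi_k$ unchanged. It changes the sign of $K_k$, because $K$ is symmetric and odd. So the integral of $\Phi_kK_k$ over almost every such line vanishes, and in \eqref{Gformula} we may replace $\int_0^\infty$ by $-\int_{-\infty}^0$. We choose the half-line on which $|\eta/k-t|$ moves away from zero. Using \eqref{peetre} we get
\[
|(\Gamma K)_k(\eta,\eta')|\le Ch(\lambda)|k|^{-1}\min\big(1,\jb\lambda^{2\sigma}\jb{\eta/k}^{1-2\sigma}\big),
\]
which implies \eqref{Gker}. The $L^2$ bound follows from Young's inequality.

The two expressions for $\Gamma K$ and the relation $JL_0J=-L_0$ show that $\Gamma K(Jf,Jg)=\Gamma K(f,g)$. Since $JB_QJ=-B_Q$, the form $T_QK$ is odd.

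It remains to show that $h_Q=h*(\jb\lambda^{2\sigma}|\hat Q|)$ is, up to a constant, a majorant of $T_QK$. For the part coming from $Q'v_2$ this follows from \eqref{peetre} and $|(\Gamma K)_k|\le Ch$. The part coming from $U\partial_x$ has as its kernel a constant multiple of
\begin{equation}\label{transport}
\int k\hat U(\mu)\big[(\Gamma K)_k(\eta,\eta'+\mu)-(\Gamma K)_k(\eta-\mu,\eta')\big]\,d\mu .
\end{equation}
Differentiating \eqref{Gformula}, and using $|k\zeta_k'|\le|\beta||k|^{-1}w_k$, we find
\[
|k(\partial_\eta+\partial_{\eta'})(\Gamma K)_k(\eta,\eta')|\le Ch(\eta-\eta')|k|^{-1}\big(w_k(\eta)+w_k(\eta')\big).
\]
The two points in \eqref{transport} differ by $(\mu,\mu)$, and $|\mu\hat U(\mu)|=|\hat Q(\mu)|$. So \eqref{transport} is bounded by
\[
\frac C{|k|}\int|\hat Q(\mu)|\,h(\eta-\eta'-\mu)\int_0^1\big[w_k(\eta-t\mu)+w_k(\eta'+(1-t)\mu)\big]\,dt\,d\mu .
\]
By \eqref{peetre} this is at most $Ch_Q(\eta-\eta')|k|^{-1}(w_k(\eta)+w_k(\eta'))$. Finally $\|h_Q\|_{(\vartheta)}\le C\|h\|_{(\vartheta)}\|Q\|_{2\sigma+\vartheta}$, and $2\sigma+\vartheta\le s$.
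\end{proof}

\subsection{The selected jet}

\begin{proof}[Proof of Theorem~\ref{thm:jet}]
Choose $R$ so small that $C_2R\le1/2$ and $2(Mf,L_Qf)\le-D(f)/2$ for all $Q\in\BB_R$. This is possible by \eqref{virial} and Lemma~\ref{lem:conv}. The operator $B_Q$ is bounded on each mode $k$, so $f(t)=e^{tL_Q}g$ is well defined, and
\begin{equation}\label{damping}
\sup_{t\ge0}\|f(t)\|^2+\int_0^\infty D(f(t))\,dt\le C\|g\|^2 .
\end{equation}
By Lemma~\ref{lem:conv}, \eqref{Rbar} converges in $H^{-s}$ and $\|\bR(Q)\|_{-s}\le C\e^2$. Since $\|v\|^2\le D(f)$, we also have $\bR(Q)=S_Q''$ with $\|S_Q\|_{L^1(\R)}\le C\e^2$. Here $S_Q$ is defined by \eqref{Rbar} with $\Pi(v_1v_2)$ in place of $\RR$.

Put $K^Q_\varphi=(1-T_Q)^{-1}R_\varphi\in\KK_\gamma$. By \eqref{homol}, the time derivative of $\Gamma K^Q_\varphi(f(t),f(t))$ is $-(\varphi,\RR(f(t)))$. By \eqref{damping} there are times $t_n\to\infty$ with $D(f(t_n))\to0$. Along them $\hat f$ tends to zero in $L^2$ on each bounded set of frequencies. By \eqref{Gker} and dominated convergence, the part of $\Gamma K_\varphi^Q$ with $|\xi|>N$ has an operator norm which tends to zero as $N\to\infty$. Hence $\Gamma K^Q_\varphi(f(t_n),f(t_n))\to0$, and we conclude that
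\begin{equation}\label{Rform}
(\varphi,\bR(Q))=\sum_j\Gamma K^Q_\varphi(\tilde g_j,\tilde g_j).
\end{equation}
Since $T_Q$ is linear in $Q$, the resolvent identity and Lemma~\ref{lem:forms} now give
\[
\|\bR(Q)-\bR(\tilde Q)\|_{-s}\le C\e^2\|Q-\tilde Q\|_s,\qquad Q,\tilde Q\in\BB_R .
\]

The operator $A^{-1}$ maps $H^{-s}$ to $H^{2p-s}\subset H^s$. The Fourier transform of $\bR(Q)$ is bounded by $C\e^2\eta^2$, so the velocity of $A^{-1}\bR(Q)$ has $L^2$ norm at most $C\e^2$. For small $\e_*$ the map $A^{-1}\bR$ is thus a contraction of $\BB_R$, which is closed in $H^s$. This gives $Q_*$ and the two bounds.

If $Q_*=0$ then $S_0''=0$, and so $S_0=0$ because $S_0\in L^1$. On the other hand, $f(t)=e^{tL_0}g$ satisfies $\frac d{dt}\|v\|^2=-2(v_1,v_2)$, and $\|v(t_n)\|\to0$. Therefore $\int S_0\,dy=\frac12\sum_j\|\nabla\Delta^{-1}\tilde g_j\|^2$, which vanishes only if all the $g_j$ are zonal.
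\end{proof}

\section{The fast dynamics}\label{sec:fast}

We now restore the noise and the dissipation. The dissipative wave number $\Lambda$, and two quantities derived from it, are
\[
\Lambda=\nu^{-1/(2p+2\sigma)},\qquad \rho=\Lambda^{s-p},\qquad F_*=\Lambda^{-p-s}=\rho\Lambda^{-2s}.
\]
Thus $X_\Lambda(f)=D(f)+\nu\|f\|_p^2$, and $\rho$ is a positive power of $\nu$. Our target is the closed set
\[
\GG=\{\omega\in\HH:G_\Lambda(\omega)\le\delta^2\}.
\]
We will impose finitely many smallness conditions on $\delta\in(0,1)$, the first being $4C_1\delta\le\min(1,2a_1)$. The constants which enter these conditions do not depend on $\delta$. Once $\delta$ is fixed, other constants may depend on it. We then decrease $\e_*\le\delta$, and take $\nu\le\nu_0$, as often as needed. Time will run up to $2T$, where
\[
T=\Theta/\nu,\qquad 2\le\Theta\le1/\nu .
\]

For $I$ as in Proposition~\ref{prop:key}, It\^o's formula gives
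\begin{equation}\label{ito}
dI\le\Big[-D+C_1G_N^{1/2}X_N-2a_1\nu\big(\|f\|_p^2+\|\chi^{1/2}Q\|_p^2\big)+C\nu\e^2\Big]dt+dm,
\end{equation}
where $m$ is a continuous local martingale whose quadratic variation satisfies $d[m]\le C\nu\e^2I\,dt$. We will use the exponential martingale inequality
\[
\P\Big(\sup_t\big(m_t-\tfrac\lambda2[m]_t\big)>x\Big)\le e^{-\lambda x},\qquad m_0=0,\quad\lambda,x>0 .
\]
If $[m]\le V$, it implies $\P(\sup_t|m_t|>x)\le2e^{-x^2/2V}$.

\subsection{Reaching the set $\GG$}

\begin{proposition}\label{prop:hit}
If $\E\|\omega(0)\|^2\le1$, then $\omega$ enters $\GG$ by time $T$ with probability at least $1-C/\Theta$.
\end{proposition}

The following lemma is the heart of the paper. Its hypotheses involve no power of $\nu$, yet its conclusion makes $f$ of size $\Lambda^{-s}$.

\begin{lemma}\label{lem:entry}
There exist a constant $\alpha>0$ and a deterministic time $T_1\le C\Lambda^{2\sigma}$ with the following property. If $\|\omega(0)\|^2\le\alpha$, then outside an event of probability at most $2e^{-c/\rho^2}$ the condition
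\begin{equation}\label{maximal}
\int_0^t\|\omega\|_p^2\,dt'\le\alpha(1+t)\quad\text{for all }t\le T_1
\end{equation}
implies that $\omega(T_1)\in\GG$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:entry}]
We let the resolution grow with time. Put $N=N(t)=(4+\theta t)^{1/(2\sigma)}$, where $\theta>0$ is chosen below, and define $T_1$ by $N(T_1)=\Lambda$. Let $I=E(f)+(\chi_NQ,Q)$ and $G(t)=N^{2s}I$. Let $\tau$ be the first time at which $G\ge\delta^2$, or $T_1$ if that is earlier.

Since $\chi_{N(t)}$ decreases with $t$, \eqref{ito} remains valid. For $t\le\tau$ it gives
\[
dI\le\big[-\tfrac12X_N+N^{-2p-2\sigma}\|f\|_p^2+C\nu\e^2\big]dt+dm .
\]
By Lemma~\ref{lem:interp} there is $C_3\ge1$ with $I\le C_3N^{2\sigma}X_N+N^{-2s}\|Q\|_s^2$. Choose $\theta$ so that $\theta(1+s/\sigma)C_3=1/2$. Then
\[
I\,\frac d{dt}N^{2s+2\sigma}=\theta(1+s/\sigma)N^{2s}I\le\tfrac12N^{2s+2\sigma}X_N+\|Q\|_s^2 .
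\]
Now $N^{2s+2\sigma}I=(4+\theta t)G$ and $\nu N^{2s+2\sigma}\le\rho^2$. Since $s<p$, we obtain
\begin{equation}\label{entryineq}
d\big((4+\theta t)G\big)\le\big[\|\omega\|_p^2+C\rho^2\big]dt+(4+\theta t)\,d\tilde m,\qquad d\tilde m=N^{2s}dm .
\end{equation}
The martingale $\tilde m$ satisfies
\[
[\tilde m]_\tau\le C\nu\int_0^\tau N^{2s}G\,dt\le C\nu\Lambda^{2s}T_1\le C\rho^2 .
\]
So $\sup_{t\le\tau}|\tilde m_t|\le\delta^2/8$ outside an event of probability at most $2e^{-c/\rho^2}$. An integration by parts then bounds the integral of the last term of \eqref{entryineq} by $(4+\theta t)\delta^2/4$.

We have $G(0)\le C\alpha$. If \eqref{maximal} holds, \eqref{entryineq} therefore gives $G(t)\le C_4(\alpha+\rho^2)+\delta^2/4$ for $t\le\tau$. Take $\alpha=\delta^2/(4C_4)$, and $\nu_0$ so small that $\rho^2\le\alpha$. Then $G(\tau)<\delta^2$, which forces $\tau=T_1$ and $\omega(T_1)\in\GG$.
\end{proof}

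\begin{proof}[Proof of Proposition~\ref{prop:hit}]
Assume that $\e_*^2\le a_1\alpha/2$. By \eqref{moment}, the martingale in \eqref{enst} has variance at most $C\Theta$ at time $T$. The inequalities of Markov and Chebyshev then show that, with probability at least $1-C/\Theta$,
\begin{equation}\label{budget}
\int_0^T\|\omega\|_p^2\,dt\le\alpha T/2 .
\end{equation}
Define stopping times by $S_0'=0$ and
\begin{align*}
S_n&=\inf\{t\ge S'_{n-1}:\|\omega(t)\|^2\le\alpha\},\\
S_n'&=\inf\Big\{t\ge S_n:\int_{S_n}^t\|\omega\|_p^2\,dt'\ge\alpha(1+t-S_n)\Big\}.
\end{align*}
On $[S'_{n-1},S_n)$ we have $\|\omega\|_p^2\ge\|\omega\|^2>\alpha$. Hence any $t$ which lies in none of the intervals $(S_n,S_n')$ satisfies
\[
\int_0^t\|\omega\|_p^2\,dt'\ge\alpha\big(t+\#\{n\ge1:S_n'\le t\}\big).
\]
On the event \eqref{budget} it follows that $T\in(S_n,S_n')$ for some $n$, and that $S_n+n-1\le T/2$. Thus $n\le T$. As $T_1\le T/2$ for small $\nu$, we also have $S_n+T_1\le T<S_n'$. So \eqref{maximal} holds for the solution restarted at $S_n$.

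We apply Lemma~\ref{lem:entry} and the strong Markov property at each finite $S_n$ with $n\le T$. The exceptional events have total probability at most $2Te^{-c/\rho^2}\le C\nu\le C/\Theta$.
\end{proof}

\subsection{Staying near the set $\GG$}

From now on $P=P_\Lambda$ and $Q_h=Q-PQ$. We set
\[
F=E(f)+\|Q_h\|^2,\qquad X=X_\Lambda(f)+\nu\|Q_h\|_p^2 ,
\]
so that $G_\Lambda=\|PQ\|_s^2+\Lambda^{2s}F$. With $c_0=a_1/4$, the decreasing function
\[
\Psi(t)=e^{-c_0\nu t}\min\big(\Lambda^{2s},(\nu t)^{-s/p}\big)
\]
satisfies
\begin{equation}\label{heat}
\|Pe^{-\nu tA}\|_{H^{-s}\to H^s}\le Ce^{-c_0\nu t}\Psi(t),\qquad \nu\int_0^\infty\Psi\,dt\le C .
\end{equation}
The second bound uses $s<p$.

The zonal noise enters through $Z(t)=\sqrt\nu\int_0^te^{-\nu(t-t')A}P\,dW(t')$. Computing mode by mode, we find
\[
\E\|Z(t)\|_s^2\le C\e_0^2,\qquad \E\|Z(t)-Z(t')\|_s^2\le C\e_0^2|\nu(t-t')|^{1-s/p}.
\]
Since $Z$ is Gaussian, Kolmogorov's criterion bounds the expected supremum of $\|Z\|_s$ over any interval of length $1/\nu$ by $C\e_0$. Gaussian concentration and a union bound then give
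\begin{equation}\label{gauss}
\P\Big(\sup_{t\le2T}\|Z(t)\|_s>b\Big)\le\pi(b):=C\Theta e^{-cb^2/\e_0^2}.
\end{equation}
When $\e_0=0$ we have $Z=0$, and we put $\pi(b)=0$ for all $b\ge0$.

\begin{proposition}\label{prop:stay}
Let $\omega(0)\in\GG$ and $0\le b\le\delta/4$. With probability at least $1-C\nu-\pi(b)$ we have, for all $t\le2T$,
\begin{equation}\label{stay}
\|Z(t)\|_s\le b,\qquad G_\Lambda(\omega(t))\le4\delta^2,\qquad\int_0^t\Psi(t-t')X(t')\,dt'\le C_5\delta^2,
\end{equation}
and $F(t)\le3F_*$ for $1/\nu\le t\le2T$. The constant $C_5$ does not depend on $\delta$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:stay}]
Let $\tau$ be the first time at which $G_\Lambda\ge4\delta^2$, or $2T$ if that is earlier. All processes below are stopped at $\tau$. We apply \eqref{ito} with $N=\Lambda$ and $\chi=1-P$. With $c_1=\min(1,2a_1)/4$ it gives
\[
dF\le(-2c_1X+C\nu\e^2)\,dt+dm,\qquad d[m]\le C\nu F\,dt .
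\]
Lemma~\ref{lem:interp} and the bound $\|Q_h\|\le\Lambda^{-p}\|Q_h\|_p$ show that $F\le C\Lambda^{2\sigma}X$. Hence $d[m]\le C\Lambda^{-2p}X\,dt$. For each integer $i\ge0$, the exponential martingale inequality yields
\[
m_t-m_i\le c_1\int_i^tX\,dt'+F_*\quad\text{for all }t\in[i,\tau],
\]
except with probability $e^{-c\Lambda^{2p}F_*}=e^{-c/\rho}$. We also have $d[m]\le C\nu\Lambda^{-2s}dt=C\Lambda^{-2\sigma}F_*^2\,dt$. So the oscillation of $m$ on $[i,i+1]$ is at most $F_*$, except with probability $2e^{-c\Lambda^{2\sigma}}$.

We take a union bound over $i\le2T\le2\nu^{-2}$ and use \eqref{gauss}. With the stated probability we then have $\sup_{t\le2T}\|Z\|_s\le b$ and
\begin{equation}\label{local}
F(t)+c_1\int_{t'}^tX\le F(t')+C\nu\e^2(t-t')+2F_*,\qquad0\le t'\le t\le\tau .
\end{equation}
The rest of the proof takes place on this event.

Whenever $F>F_*$ we have $c_1X\ge c\Lambda^{-2\sigma}F_*=c\nu/\rho$. If $F>F_*$ on $(t',t)$ and $\nu$ is small, \eqref{local} therefore gives $F(t)+\nu(t-t')\le F(t')+2F_*$. Take for $t'$ the last time up to $t$ at which $F\le F_*$, or $0$ if there is none. The latter case is impossible when $t\ge1/\nu$, because $F(0)+2F_*<1$. We obtain
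\begin{equation}\label{Fbound}
F(t)\le F(0)+3F_*\ \text{ for }t\le\tau,\qquad F(t)\le3F_*\ \text{ for }1/\nu\le t\le\tau .
\end{equation}

Since $\rho\le\delta^2$ and $\e\le\delta$, \eqref{local} also gives $\int_{t'}^tX\le C\delta^2(\Lambda^{-2s}+\nu(t-t'))$. We write $\Psi=\int_0^{\Lambda^{2s}}\mathbf 1_{\{\Psi>l\}}\,dl$ and use that each set $\{\Psi>l\}$ is an interval. With \eqref{heat} this yields
\[
\int_0^t\Psi(t-t')X(t')\,dt'\le C\delta^2\Big(1+\nu\int_0^\infty\Psi\Big)\le C_5\delta^2,\qquad t\le\tau .
\]

Finally we apply Duhamel's formula to the first equation of \eqref{split}. By \eqref{heat} and the bound $\|\RR(f)\|_{-s}\le CX$,
\[
\|PQ(t)\|_s\le\delta+CC_5\delta^2+b\le3\delta/2,
\]
provided that $\delta$ is small. With \eqref{Fbound} we get $G_\Lambda(\omega(\tau))\le\frac94\delta^2+\delta^2+3\rho<4\delta^2$ for small $\nu$. Hence $\tau=2T$.
\end{proof}

\section{Convergence of $Q$ towards $Q_*$}\label{sec:conv}

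\begin{proposition}\label{prop:conv}
There is $\kappa_0>0$ such that the following holds. Let $\omega(0)\in\GG$ and $0\le b\le\delta/4$. With probability at least $1-C\nu-\pi(b)$ we have, for all $t\in[T,2T]$,
\begin{equation}\label{final}
\|f(t)\|^2\le3F_*,\qquad\|\omega(t)-Q_*\|\le C\big(\Lambda^{-\kappa_0}+b+e^{-c\Theta}\big).
\end{equation}
\end{proposition}

The idea is to add to $Q$ a small quadratic function of $f$ which cancels the fast term $\RR(f)$. Let $K_\varphi=(1-T_{Q_*})^{-1}R_\varphi$, so that $\|K_\varphi\|_{[\gamma]}\le C\|\varphi\|_s$. Let $K_\varphi^\ell$ be the form obtained by restricting its kernel to $|\eta-\eta'|\le\ell$, where $\ell=\Lambda^{(2\sigma-1)/(4p)}$. It is still odd, and
\begin{equation}\label{trunc}
\|K^\ell_\varphi\|_{[\sigma]}\le C\|\varphi\|_s,\qquad\|K_\varphi-K_\varphi^\ell\|_{[\sigma]}\le C\ell^{\sigma-\gamma}\|\varphi\|_s .
\end{equation}
We define the zonal distribution $\CC(f,g)$ by $(\varphi,\CC(f,g))=\Gamma K^\ell_\varphi(f,g)$. By Lemma~\ref{lem:forms},
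\begin{equation}\label{Cbound}
\|\CC(f,g)\|_{-s}\le C\|f\|\|g\| .
\end{equation}
Put $q=P(Q-Q_*)$. We fix $\kappa_0>0$ so small that $\Lambda^{-\kappa_0}$ is at least as large as each of $\rho^{1/4}$, $\ell^{\sigma-\gamma}$, $\Lambda^{1/2-\sigma}$ and $\Lambda^{-s}$.

\begin{lemma}\label{lem:corr}
We have, in $H^{-s}$,
\[
d\,\CC(f,f)=\big[-\RR(f)+\nu AQ_*+e\big]dt+dn,\qquad dn=2\sqrt\nu\sum_j\CC(f,\tilde g_j)\,dW^j .
\]
At any time at which $F\le3F_*$, the error satisfies
\[
\|e\|_{-s}\le C\|q\|_sX+C\Lambda^{-\kappa_0}(X+\nu).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
We apply It\^o's formula to $\Gamma K_\varphi^\ell(f,f)$, and use \eqref{homol} with $PQ$ in place of $Q$. Recall that $(1-T_{Q_*})K_\varphi=R_\varphi$. By \eqref{Rform} and \eqref{steady} we also have $\sum_j\Gamma K_\varphi(\tilde g_j,\tilde g_j)=(\varphi,AQ_*)$. This gives the stated equation, with
\begin{align*}
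(\varphi,e)={}&\big[(1-T_{Q_*})(K_\varphi-K^\ell_\varphi)+T_{PQ-Q_*}K^\ell_\varphi\big](f,f)-\nu\sum_j\Gamma(K_\varphi-K^\ell_\varphi)(\tilde g_j,\tilde g_j)\\
&+2\,\Gamma K^\ell_\varphi\big(f,B_{Q_h}f-(1-\Pi)(v\cdot\nabla f)\big)-2\nu\,\Gamma K_\varphi^\ell(f,Af).
\end{align*}
Let $\|\varphi\|_s\le1$. Theorem~\ref{thm:jet} gives $\|Q_*-PQ_*\|_s\le C\rho^2$. By \eqref{KD}, \eqref{trunc} and Lemma~\ref{lem:forms}, the first line is therefore bounded by
\[
C\big(\ell^{\sigma-\gamma}+\|q\|_s+\rho^2\big)D(f)+C\nu\ell^{\sigma-\gamma}.
\]

Since $\|Q_h\|_p\le\Lambda^{p+\sigma}X^{1/2}$, we have
\[
\|U_h\|_{L^\infty}\le C\Lambda^{\sigma-1/2}X^{1/2},\qquad\|Q_h'\|\le\Lambda^{1+\sigma}X^{1/2}.
\]
Lemma~\ref{lem:interp} then gives $\|B_{Q_h}f\|+\|v\cdot\nabla f\|\le C\Lambda^sX$. So the first term of the second line is at most $C\|f\|\Lambda^sX\le C\rho^{1/2}X$.

For the last term we use the decay in \eqref{Gker}. Write $\xi'=(k,\eta')$. Where $|\eta-\eta'|\le\ell$ we have $\jb{\xi'}\le C\ell\jb\xi$, and hence
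\[
\jb{\eta-\eta'}^{2\sigma}|\xi|^{1-2\sigma}a(\xi')\le C\ell^{p+3\sigma-1/2}\big(\jb\xi\jb{\xi'}\big)^{p+1/2-\sigma}.
\]
As $3\sigma<p$, Young's inequality and Lemma~\ref{lem:interp} give
\[
\nu|\Gamma K_\varphi^\ell(f,Af)|\le C\nu\ell^{2p}\|f\|^2_{p+1/2-\sigma}\le C\ell^{2p}\Lambda^{1-2\sigma}X=C\Lambda^{1/2-\sigma}X .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conv}]
Put $t_0=1/\nu$ and $z=q+P\CC(f,f)$. By \eqref{split} and Lemma~\ref{lem:corr}, the terms $\RR(f)$ and $\nu AQ_*$ cancel, and
\begin{equation}\label{zeq}
dz=\big[-\nu Az+\nu AP\CC(f,f)+Pe\big]dt+P\,dn+\sqrt\nu\,P\,dW .
\end{equation}

We first bound the stochastic convolution
\[
Y(t)=\int_{t_0}^te^{-\nu(t-t')A}\mathbf 1_{\{F(t')\le3F_*\}}P\,dn(t').
\]
For an integer $i$, let $Y_i(t)$, $t\le i$, be the same integral with $e^{-\nu(i-t')A}$ in place of $e^{-\nu(t-t')A}$. It is a martingale in $H^s$. By \eqref{heat} and \eqref{Cbound}, its quadratic variation is at most
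\[
C\nu F_*\int_0^\infty\Psi^2\,dt\le CF_*\Lambda^{2s}=C\rho .
\]
For $t\in[i-1,i]$ we have $Y(t)=e^{\nu(i-t)A}PY_i(t)$, and this operator is bounded uniformly because $\nu\Lambda^{2p}\le1$. The Burkholder--Davis--Gundy inequality in Hilbert space and a union bound over $i$ give, for every integer $j\ge1$,
\[
\P\Big(\sup_{t_0\le t\le2T}\|Y(t)\|_s>\rho^{1/4}\Big)\le C_j\nu^{-2}\rho^{j/2}.
\]
For a large fixed $j$ this is at most $C\nu$. We now work on the event where $\sup\|Y\|_s\le\rho^{1/4}$ and the conclusions of Proposition~\ref{prop:stay} hold. There $F\le3F_*$ on $[t_0,2T]$, so the indicator in $Y$ equals one.

We apply Duhamel's formula to \eqref{zeq} from time $t_0$. By \eqref{Cbound}, $\|\CC(f,f)\|_{-s}\le CF_*$ and $\|P\CC(f,f)\|_s\le C\rho$. In particular $\|z(t_0)\|_s\le C$. Moreover
\[
\int_0^\infty\|\nu APe^{-\nu tA}\|_{H^{-s}\to H^s}\,dt\le C\int_0^\infty\min\big(\nu\Lambda^{2p+2s},t^{-1}(\nu t)^{-s/p}\big)\,dt\le C\Lambda^{2s},
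\]
so the term $\nu AP\CC(f,f)$ contributes at most $C\rho$. The last term of \eqref{zeq} contributes $Z(t)-e^{-\nu(t-t_0)A}Z(t_0)$, whose norm is at most $2b$. The term $Pe$ is bounded by Lemma~\ref{lem:corr}, \eqref{heat} and \eqref{stay}. Setting
\[
\varpi(t)=e^{-c_0\nu(t-t_0)}+\Lambda^{-\kappa_0}+b,
\]
we arrive at
\[
\|q(t)\|_s\le C\varpi(t)+C_6\int_{t_0}^te^{-c_0\nu(t-t')}\Psi(t-t')X(t')\|q(t')\|_s\,dt',
\]
where $C_6$ does not depend on $\delta$.

Now $e^{-c_0\nu(t-t')}\varpi(t')\le\varpi(t)$. By \eqref{stay}, the finite number $\Sigma=\sup_{[t_0,2T]}\|q\|_s/\varpi$ therefore satisfies $\Sigma\le C+C_6C_5\delta^2\Sigma$. Our last condition on $\delta$ is $C_6C_5\delta^2\le1/2$, which gives $\Sigma\le2C$.

For $t\ge T$ we have $\nu(t-t_0)\ge\Theta/2$. Since
\[
\|\omega-Q_*\|\le\|f\|+\|Q_h\|+\|q\|+\|Q_*-PQ_*\|,
\]
the bounds \eqref{final} follow.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:zonal}}\label{sec:proof}

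Invariant measures exist by Proposition~\ref{prop:exist}. Assume that $\e_*^2\le a_1$. By \eqref{moment} the bounds of Theorem~\ref{thm:main} are trivial for $\nu\ge\nu_0$, so we take $\nu\le\nu_0$.

Suppose first that $\E\|\omega(0)\|^2\le1$, and let $\tau$ be the time at which $\omega$ first enters $\GG$. By Proposition~\ref{prop:hit}, $\tau\le T$ with probability at least $1-C/\Theta$. In that case $2T-\tau\in[T,2T]$. By the strong Markov property and Proposition~\ref{prop:conv},
\begin{equation}\label{together}
\P\big(\text{\eqref{final} fails at time }2T\big)\le C/\Theta+\pi(b).
\end{equation}
Since $\E\|\omega(2T)-Q_*\|^2\le C$, the Cauchy--Schwarz inequality gives
\[
\E\|\omega(2T)-Q_*\|\le C\big(\Lambda^{-\kappa_0}+b+\Theta^{-1/2}+\pi(b)^{1/2}\big).
\]
If $\e_0=0$, take $\Theta=1/\nu$ and $b=0$. The right-hand side is then at most $C\nu^\kappa$, for any $\kappa\le\min(1/2,\kappa_0/(2p+2\sigma))$. If $\e_0>0$, take $\Theta=\min(\nu^{-1},\e_0^{-2})$ and $b=C_7\e_0|\log\e_0|^{1/2}$, with $C_7$ so large that $\pi(b)\le C\e_0^2$. These choices are admissible when $\e_*$ is small, and the right-hand side is at most $C(\nu^\kappa+b)$.

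By Proposition~\ref{prop:exist}, the hypothesis $\E\|\omega(0)\|^2\le1$ holds when $\omega(0)$ has law $\mu^\nu$. By \eqref{moment}, it also holds for any solution restarted at any sufficiently late time. This proves the two bounds of Theorem~\ref{thm:main} and their versions in Theorem~\ref{thm:zonal}. The convergence in $H^r$ follows by interpolation with $\int\|\omega-Q_*\|_p^2\,d\mu^\nu\le C$.

To prove \eqref{mass}, we apply \eqref{together} to the stationary solution with
\[
b=\delta/4,\qquad\Theta=\min\big(\nu^{-1},\exp(cb^2/(2\e_0^2))\big),
\]
where $c$ is the constant in \eqref{gauss}. We obtain $\mu^\nu\{\|f\|^2>3F_*\}\le C(\nu+e^{-c'/\e_0^2})$ with $c'>0$. After decreasing $\kappa$ and $\nu_0$ we have $3F_*\le\nu^{2\kappa}$, and \eqref{mass} follows.

Finally, closed balls of $H^p$ are compact in $L^2_{\rm loc}$, so the family $\mu^\nu$ is tight there. For each $x>0$ the set $\{\|\omega-\Pi\omega\|\le x\}$ is closed in $L^2_{\rm loc}$. By \eqref{mass} and the portmanteau theorem, every limit point gives it mass at least $1-Ce^{-c/\e_0^2}$. Letting $x\to0$ completes the proof.\qed

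\end{document}
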